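\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathcal C}
\newcommand{\WW}{\mathcal W}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\pn}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\title{$C^\infty$ regularity of the lower strata of the singular set\\ in the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the one-phase Stefan problem in $\R^n$ and a singular point whose blow-up vanishes on a plane of dimension $m\le n-2$. We prove that all nearby singular points lie on one $m$-dimensional $C^\infty$ submanifold of space-time. No exceptional set is removed. At these points the solution has no Taylor expansion beyond order two, and the existing $C^\infty$ partial regularity theorems discard them. Our proof uses no expansion. It is an induction on scales in algebras of traces of smooth functions on finite subsets of the singular set.
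\end{abstract}

\section{Introduction}

\subsection{The Stefan problem}
The one-phase Stefan problem describes ice melting in water. After integrating the temperature in time it becomes the obstacle problem
\begin{equation}\label{eq:stefan}
\begin{cases}
\Delta u-\de_t u=\chi_{\{u>0\}},\quad u\ge0 &\text{in }\Omega\times(0,T)\subseteq\R^n\times\R,\\
\de_t u>0&\text{in }\{u>0\}.
\end{cases}
\end{equation}
The ice occupies $\{u=0\}$ and the temperature is $\de_tu$. Solutions are always assumed locally bounded.

By \cite{C77,KN77}, the free boundary $\de\{u>0\}$ is a $C^\infty$ hypersurface outside a closed set $\Sigma$ of singular points. At $X=(x,t)\in\Sigma$ we have
\begin{equation}\label{eq:blowup}
u(x+y,t+s)=p_X(y)+o(|y|^2+|s|),
\end{equation}
where $p_X\ge0$ is a quadratic form with $\Delta p_X=1$. This splits $\Sigma$ into the strata
\[
\Sigma_m:=\{X\in\Sigma:\dim\{p_X=0\}=m\},\qquad m=0,\dots,n-1 .
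\]
In $\R^3$, a point of $\Sigma_2$ is where two melting fronts meet, a point of $\Sigma_1$ is where a neck of ice pinches off, and a point of $\Sigma_0$ is where a piece of ice disappears.

\subsection{The singular set: known results}
The basic question about $\Sigma_m$ is how smooth an $m$-dimensional manifold containing it can be. So far, $C^\infty$ answers have been confined to the top stratum $m=n-1$.
\begin{itemize}
\item For the stationary obstacle problem, Caffarelli \cite{C98} obtained $C^1$ manifolds. Figalli and Serra \cite{FS19} improved this outside sets of anomalous points. Franceschini and Zato\'n \cite{FZ25}, building on \cite{FRS20}, reached $C^\infty$ outside a set of dimension at most $n-2$, and deduced that the smooth part is very unstable under monotone perturbations. Their exceptional set contains all the strata with $m\le n-2$.

\item For \eqref{eq:stefan}, Blanchet \cite{B06} and Lindgren and Monneau \cite{LM15} covered the strata by manifolds that are $C^1$ in space and $C^{1/2}$ in time. Figalli, Ros-Oton and Serra \cite{FRS24} proved that $\Sigma$ has parabolic dimension at most $n-1$ (see \cite{MR26} for general right hand sides). They also covered $\Sigma$ by $C^\infty$ manifolds outside a set of parabolic dimension at most $n-2$. Again, this set contains all the lower strata.

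\item G.~Colombo \cite{Col25} extended the analysis of \cite{FRS24} to the remaining points of the top stratum, and proved that the exceptional set is parabolically $(n-2)$-rectifiable. He deduced that for $n=4$ the free boundary is smooth at almost every time. Carducci, R.~Colombo and Torres-Latorre \cite[Section 1.3]{CCT26} observe that his argument and Sard's theorem show that almost every time slice misses $\Sigma_{n-1}$, in any dimension. They single out the lower strata as the remaining obstruction.
\end{itemize}
There is a structural reason for this gap. The $C^\infty$ theorems come from expansions of $u$ to every order, combined with Whitney's extension theorem. But at \emph{every} point of $\Sigma_m$ with $m\le n-2$, the error in \eqref{eq:blowup} fails to be $O((|y|^2+|s|)^{1+\alpha})$ for all $\alpha>0$ \cite{FRS24}. So there is no next term to expand.

\subsection{Main results of this paper}
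We show that the lower strata are nevertheless smooth.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $u$ solve \eqref{eq:stefan}, and let $X_\circ\in\Sigma_m$ with $m\le n-2$. Then there are a neighbourhood $U$ of $X_\circ$ and an $m$-dimensional $C^\infty$ submanifold $\MM\subset\R^{n+1}$ such that
\[
\Sigma\cap U\subseteq\MM\qquad\text{and}\qquad T_{X_\circ}\MM=\{p_{X_\circ}=0\}\times\{0\}.
\]
\end{theorem}

Smoothness is meant in the Euclidean structure of $\R^{n+1}$. The manifold contains all singular points near $X_\circ$, of any stratum, and no nondegeneracy is assumed. For instance, the neck singularities of any block of ice melting in $\R^3$ lie locally on a $C^\infty$ curve.

Since the tangent plane is horizontal, the theorem also controls how the lower strata are distributed in time.

\begin{corollary}\label{cor:main}
Let $u$ solve \eqref{eq:stefan} and let $m\le n-2$.
\begin{enumerate}[label=\upshape(\roman*)]
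\item There are countably many $C^\infty$ submanifolds $\MM_i\subset\R^{n+1}$, of dimension at most $m$, such that each point of $\Sigma_m$ is a critical point of $t|_{\MM_i}$ for some $i$.
\item Outside countably many $C^\infty$ submanifolds of dimension less than $m$, each $(x,t)\in\Sigma_m$ has the following property: for every $k$,
\[
|t'-t|=O(|x'-x|^k)\qquad\text{as }\Sigma\ni(x',t')\to(x,t).
\]
\item The projection of $\Sigma_m$ on the time axis has Hausdorff dimension zero.
\end{enumerate}
\end{corollary}

With the fact about $\Sigma_{n-1}$ recalled above, (iii) shows that the free boundary is smooth at almost every time in any dimension. Our proofs use no result on the top stratum and add nothing about it. They rely on the direction of time, so they do not remove the exceptional set of \cite{FZ25} in the stationary problem.

\subsection{On the proofs of the main results}
We compare the translates $u_X:=u(X+\,\cdot\,)$, $X\in\Sigma$, with each other, and never with a model solution. Fix a point $P$ at parabolic distance $\rho$ in the past of the origin, well inside the water. We show that the function $X\mapsto u_X(P)$ agrees on $\Sigma$ with a $C^\infty$ function whose gradient is $O(\rho^{9/5})$. Its actual gradient is much larger. The difference of the two functions is therefore a nondegenerate smooth equation for $\Sigma$.

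\subsubsection{Comparing translates}
Near a point of a lower stratum the ice is close to a subspace of codimension two, which the heat equation does not see. Hence $u_X-u_{X'}$ behaves like a caloric function without constant or linear part. A blow-up argument in the style of \cite{S97} gives $|u_X-u_{X'}|\lesssim|X-X'|\rho^{2-\eps}$ at scale $\rho$. The same argument shows that the free boundary is regular, with almost scale-invariant bounds, in a backward region wider than any parabola.

Regions of this kind were used for the top stratum in \cite{FRS24}. In mean curvature flow they appear in \cite{BL25}; see also \cite{SWX25}, where cylindrical singular sets are placed on $C^{2,\alpha}$ manifolds.

\subsubsection{A boundary relation}
At regular points $\sqrt u$ is smooth up to the free boundary, which is also the idea behind the square Ansatz of \cite{FZ25}. A finite difference of $\sqrt u$ of high order is therefore negligible. This expresses the value of $u_X$ near the ice through values farther from it, by an algebraic formula with a small Lipschitz constant.

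\subsubsection{Induction on the radius}
Take a finite set $E\subset\Sigma$. We measure $X\mapsto u_X(P)$, on the part of $E$ in a ball of radius $R$, by the least norm of a smooth extension. Such trace norms are the basic object in Whitney's extension problem \cite{W34,F06}. Passing from radius $R/2$ to radius $R$ loses a constant. The boundary relation and a Liouville theorem recover it. The bound that results does not depend on $E$.

A function may have a $C^k$ extension for every $k$ and no $C^\infty$ extension \cite{P98}. We therefore use norms that involve all derivatives at once, with an effective order that grows as $R\downarrow0$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the classical facts that we use. Section \ref{sec:translates} compares translates and proves the backward regularity. Section \ref{sec:smooth} carries out the induction. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:geometry}.

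\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For $P=(x,t)$ we write $|P|$ for the Euclidean norm and $\pn P:=\max\{|x|,|t|^{1/2}\}$. Open Euclidean balls are denoted by $B_\rho\subset\R^n$ and $\BB_R(X)\subset\R^{n+1}$. We set
\[
Q_\rho:=\overline{B_\rho}\times[-\rho^2,0],\qquad \CC_\rho:=B_\rho\times(-\rho^2,\rho^2),\qquad S(\rho,w):=\sup_{Q_\rho}|w| .
\]
The symbols $\nabla$ and $D^2$ act in space, while $\de^\beta$ denotes a derivative in all $n+1$ variables.

We use three standard facts about the heat equation.
\begin{itemize}
\item If $V\subset\R^n$ is a subspace of codimension two, then $V\times\R$ is polar. In particular it is removable for locally bounded caloric functions.
\item An ancient caloric function bounded by $C(1+\pn P)^{2-\eps}$ is an affine function of $x$.
\item If $|w|$ is subcaloric in $Q_2$, then $S(1,w)\le C\|w\|_{L^1(Q_2)}$.
\end{itemize}

\subsection{Known results}
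The constants and the modulus of continuity $\omega$ below are uniform on compact subsets of $\Omega\times(0,T)$. See also \cite[Section 3]{FRS24}.

\begin{enumerate}[label=\upshape(K\arabic*)]
\item\label{K1} \cite{C77,CF79} We have $|D^2u|+|\de_tu|\le C$. If $X$ is a free boundary point, then $|\de_tu_X|+(D^2u_X)_-\le\omega(\rho)$ in $\CC_\rho$.

\item\label{K2} \cite{B06,LM15} The map $\Sigma\ni X\mapsto p_X$ is continuous, and $S(\rho,u_X-p_X)\le\omega(\rho)\rho^2$ for $X\in\Sigma$.

\item\label{K3} \cite{C77,KN77}, see also \cite{CPS04}. There is $\eps_\circ>0$ with the following property. Say that $u$ is \emph{flat at $Y$ at scale $r$}, in the unit direction $e$, if
\[
|u_Y-\tfrac12(x\cdot e)_+^2|\le\eps_\circ r^2\quad\text{in }\CC_r .
\]
In this case $Y\notin\Sigma$, and in $\CC_{r/2}\cap\{u_Y>0\}$ we have, for all $\alpha$ and $i$,
\begin{equation}\label{eq:sqrt}
\de_e\sqrt{u_Y}\ge\tfrac12,\qquad |\de_x^\alpha\de_t^i\sqrt{u_Y}|\le C_{\alpha,i}\,r^{1-|\alpha|-2i}.
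\end{equation}
\end{enumerate}

Statement \ref{K3} is the classical regularity theorem for flat free boundaries, in scale-invariant form. To see \eqref{eq:sqrt}, take $r=1$. The theorem says that the free boundary is a graph $x\cdot e=g$ and that $u_Y$ is smooth up to it, with uniform bounds. Thus $u_Y=(x\cdot e-g)_+^2\,\varphi$ with $\varphi$ smooth. By interpolation, $g$ and $\varphi-\frac12$ are small in $C^1$.

We record some consequences of \ref{K1}. The function $u$ is $C^1$ and $|\nabla u|\le C\sqrt u$. Hence
\begin{equation}\label{eq:positive}
u_Y>0\ \text{ in }\CC_{c\sqrt{u(Y)}},\qquad\text{and}\qquad u_Y\le C\rho^2\ \text{ in }\CC_\rho\ \text{ if }u(Y)=0.
\end{equation}
Any directional derivative of $u$ in space-time is caloric in $\{u>0\}$ and vanishes elsewhere, so its absolute value is subcaloric. The absolute value of $u_X-u_Y$ is subcaloric too, directly from the equation. Finally $\Delta u\ge1$ in $\{u>0\}$, so
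\begin{equation}\label{eq:nondeg}
\sup_{B_\rho}u_Y(\cdot,0)\ge\frac{\rho^2}{2n}\qquad\text{for }Y\in\overline{\{u>0\}} .
\end{equation}

\subsection{Localization}
Fix $X_\circ$ as in Theorem \ref{thm:main}. Let $K$ be the intersection of $\Sigma$ with a small closed ball centred at $X_\circ$. By \ref{K2} we may assume that for each $X\in K$ there is a subspace $V_X\subset\R^n$ of codimension two with $p_X\ge c_0\dist(\cdot,V_X)^2$, where $c_0>0$ is fixed. Then
\begin{equation}\label{eq:thin}
u_X(x,t)\ge c_0\dist(x,V_X)^2-\omega(\rho)\rho^2\qquad\text{in }Q_\rho,\quad X\in K,\quad\rho\le r_0 .
\end{equation}
Here $r_0<1$ is so small that the sets $K+\CC_{8r_0}$ and $K+\BB_{8r_0}(0)$ are compactly contained in the domain. From now on all constants may depend on $u$ and $K$, unless we say otherwise. In compactness arguments we rotate the coordinates so that $V_X$ is a fixed subspace $V$, and we pass to subsequences without comment.

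\begin{lemma}\label{lem:blowup}
Let $Y_j\in\overline{\{u>0\}}$ and $s_j\downarrow0$, with $\dist(Y_j,K)\to0$ and $u(Y_j)/s_j^2\to0$. Then a subsequence of $s_j^{-2}u_{Y_j}(s_jx,s_j^2t)$ converges locally uniformly to a function $U(x)$. Either $U$ is a quadratic form, or there is $\theta\in(0,1)$ such that $u$ is flat at $Y_j$ at scale $\theta s_j$ for large $j$.
\end{lemma}

\begin{proof}
By \ref{K1} and \eqref{eq:nondeg}, a limit $U$ exists and is independent of time. It is a convex solution of $\Delta U=\chi_{\{U>0\}}$ in $\R^n$, with bounded Hessian and $0\in\de\{U>0\}$. If the convex set $\{U=0\}$ has measure zero, then $U$ is a quadratic form by Liouville's theorem. Otherwise this set has positive density at $0$, so $0$ is a regular point of $U$ \cite{C98}. Then $|U-\frac12(x\cdot e)_+^2|\le\frac12\eps_\circ\theta^2$ in $B_\theta$ for some $\theta$ and $e$.
\end{proof}

\section{Comparing translates}\label{sec:translates}

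\subsection{Two linear estimates}

\begin{lemma}\label{lem:dich}
Given $\eps\in(0,\frac12)$, there are $\eta,C>0$ depending only on $n,\eps$ such that the following holds. Let $0<s\le r$ and let $V$ be a subspace of codimension two. Let $w\in C(Q_r)$ be caloric in $\{P=(x,t):\dist(x,V)>\eta\max\{\pn P,s\}\}$, with $|w|$ subcaloric in $Q_r$. Then
\[
S(\rho,w)\le C\Big[\Big(\frac\rho r\Big)^{2-\eps}S(r,w)+\Big(\frac\rho s\Big)^{1+\eps}S(s,w)\Big]\qquad\text{for }s\le\rho\le r .
\]
\end{lemma}

\begin{proof}
Suppose that the statement fails with $\eta=1/j$ and $C=j$, for some $w_j,s_j,r_j$. Call $m_j(\rho)$ the expression in square brackets. Let $\rho_j$ maximize $S(\cdot,w_j)/m_j$ on $[s_j,r_j]$. The maximum exceeds $j$, which forces $r_j/\rho_j\to\infty$. Set
\[
\tilde w_j(x,t):=\frac{w_j(\rho_jx,\rho_j^2t)}{S(\rho_j,w_j)} .
\]
By maximality,
\[
S(\lambda,\tilde w_j)\le\lambda^{2-\eps}\ \text{ for }1\le\lambda\le r_j/\rho_j,\qquad S(\lambda,\tilde w_j)\le\lambda^{1+\eps}\ \text{ for }s_j/\rho_j\le\lambda\le1 .
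\]
Moreover $S(s_j/\rho_j,\tilde w_j)\le1/j$.

Away from $V\times\R$, the functions $\tilde w_j$ converge locally uniformly to a caloric function. The limit extends across $V\times\R$ and grows subquadratically, so it is affine. If $s_j/\rho_j\to0$, it is $O(\pn P^{1+\eps})$ at the origin. If $s_j/\rho_j\ge c>0$, it vanishes in $Q_c$. In both cases it is zero. Thus $\tilde w_j\to0$ in $L^1(Q_2)$, which contradicts $S(1,\tilde w_j)=1$.
\end{proof}

The next lemma says that the temperature decays more slowly than any power. Barriers of this type are used in \cite{FRS24}. Let
\[
D_X:=\{\xi\in\overline{B_1}:\dist(\xi,V_X)\ge\tfrac12\}.
\]

\begin{lemma}\label{lem:temp}
For every $\eps>0$ there is $c>0$ such that
\[
\de_tu_X(\rho\xi,-\rho^2)\ge c\rho^\eps\qquad\text{for all }X\in K,\ \xi\in D_X,\ \rho\le c.
\]
\end{lemma}

\begin{proof}
Let $h_\eta$ be the caloric function in $\{x\in B_2:\dist(x,V_X)>\eta\}\times(-1,0]$ with zero lateral data and initial datum $\chi_{D_X}$. As $\eta\downarrow0$, it converges locally uniformly away from $V_X\times\R$ to the corresponding solution in $B_2\times(-1,0]$. That solution is at least $2c_1(n)>0$ on $\overline{B_1}\times[-\frac12,0]$. Fix $\lambda\le\frac12$ with $\lambda^\eps\le c_1$. Then fix $\eta$ so that $h_\eta\ge c_1$ on $\lambda D_X\times\{-\lambda^2\}$.

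Let $m(\rho):=\min_{\xi\in D_X}\de_tu_X(\rho\xi,-\rho^2)$. By \eqref{eq:thin}, for $\rho\le\rho_1$ the domain of $h_\eta$, rescaled by $\rho$, lies in $\{u_X>0\}$. Comparison then gives $m(\lambda\rho)\ge\lambda^\eps m(\rho)$. For $\rho\in[\lambda\rho_1,\rho_1]$ the points $X+(\rho\xi,-\rho^2)$ stay in a fixed compact subset of $\{u>0\}$, where $\de_tu$ has a positive lower bound. The claim follows by iteration.
\end{proof}

\subsection{Lipschitz dependence on the singular point}
Fix $\eps\in(0,\frac12)$ and take $\eta$ from Lemma \ref{lem:dich}. Choose $\kappa>0$ and $r_1\le r_0$ with $\kappa+\omega(r_1)<c_0\eta^2$. For $X\in K$ and small $Y\in\R^{n+1}$, set $w:=u_{X+Y}-u_X$ and define the \emph{exit scale}
\[
s:=\inf\{s'>0:S(\rho,w)\le\kappa\rho^2\text{ for all }\rho\in[s',r_1]\}.
\]
Since $|w|\le C|Y|$, we have $s\le C|Y|^{1/2}<r_1$. If $s>0$, then $S(s,w)=\kappa s^2$.

\begin{lemma}\label{lem:exit}
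There are $c,C>0$, depending on $\eps$, such that the following holds for $|Y|\le c$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $S(\rho,w)\le C|Y|\rho^{2-\eps}+Cs^{1-\eps}\rho^{1+\eps}$ for $s\le\rho\le r_1$.
\item Suppose that $X+Y\in\overline{\{u>0\}}$, that $s^\eps\ge|Y|>0$, and that $u(X+Y)\le cs^2$. Then $u$ is flat at $X+Y$ at some scale in $[cs,s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:thin} and the choice of $\kappa$, both $u_X$ and $u_{X+Y}$ are positive at the points of $Q_{r_1}$ where $\dist(x,V_X)>\eta\max\{\pn P,s\}$. So $w$ is caloric there, and (i) follows from Lemma \ref{lem:dich}. If $s=0$, we apply that lemma with $s'\downarrow0$.

Suppose that (ii) fails with $c=1/j$, for some $X_j,Y_j,s_j$. Then $s_j\to0$. Apply Lemma \ref{lem:blowup} at $X_j+Y_j$ with scales $s_j$, and call the limit $U$. By \ref{K2}, the same rescalings of $u_{X_j}$ converge to a quadratic form $p$. By the definition of $s_j$, by (i), and since $|Y_j|\le s_j^\eps$,
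\[
\sup_{B_1}|U-p|=\kappa,\qquad \sup_{B_\rho}|U-p|\le C\rho^{2-\eps}\quad\text{for }\rho\ge1 .
\]
Hence $U$ is not a quadratic form. So $u$ is flat at $X_j+Y_j$ at scale $\theta s_j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:lip}
For every $\eps\in(0,\frac12)$ there is $C_\eps$ such that
\[
|u_{X'}(P)-u_X(P)|\le C_\eps|X'-X|\,\pn P^{2-\eps}\qquad\text{for all }X,X'\in K,\ P\in Q_{r_0}.
\]
\end{proposition}

\begin{proof}
Let $Y:=X'-X\neq0$ and $\rho:=\pn P$. We may assume $|Y|\le c$ and $\rho\le r_1$, since otherwise the bound follows from \eqref{eq:positive} or from the Lipschitz continuity of $u$. The solution is not flat at $X'$ at any scale, so $s^\eps<|Y|$ by Lemma \ref{lem:exit}(ii).

If $\rho\ge s$, then $s^{1-\eps}\rho^{1+\eps}\le s^\eps\rho^{2-\eps}$ and we use Lemma \ref{lem:exit}(i). If $\rho<s$, then $S(\rho,w)\le C\rho^2\le Cs^\eps\rho^{2-\eps}$ by \eqref{eq:positive}.
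\end{proof}

\subsection{Regularity in the past of a singular point}

\begin{proposition}\label{prop:window}
For every $\gamma\in(0,\frac1{10}]$ there is $\rho_\gamma>0$ with the following property. Let $X\in K$ and $Y=(y,-\rho^2)$, where
\[
\rho\le\rho_\gamma,\qquad |y|\le\rho^{1-\gamma},\qquad 0<u_X(Y)\le\rho^{2+4\gamma}.
\]
Then $u$ is flat at $X+Y$ at some scale $r\ge\rho^{1+2\gamma}$.
\end{proposition}

\begin{proof}
Set $\eps:=\gamma/10$ and $\sigma:=\rho^{1-\gamma}$, so that $\pn Y\le\sigma$ and $|Y|\le2\sigma$. Let $w$ and $s$ be as above. It suffices to prove
\begin{equation}\label{eq:slow}
s\ge\rho^{1+3\gamma/2},
\end{equation}
because Lemma \ref{lem:exit}(ii) then applies for small $\rho$ and gives the conclusion. We may assume $s\le\sigma$. Consider the derivative of $u_X$ along $Y$:
\[
\psi:=y\cdot\nabla u_X-\rho^2\de_tu_X,\qquad\text{so that}\qquad w(P)=\int_0^1\psi(P+\tau Y)\,d\tau .
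\]

\textbf{Step 1.} There are $C_1\ge1$ and $r_2\le r_1/4$ such that
\begin{equation}\label{eq:psi}
S(r,\psi)\le\tfrac1{32}S(4r,\psi)+C_1S(2r,w)\qquad\text{for }C_1\sigma\le r\le r_2 .
\end{equation}

If not, we find counterexamples with $C_1=j$, $r_j\to0$ and $\pn{Y_j}/r_j\to0$. Rescale $\psi_j$ and $w_j$ by $r_j$, and divide both by $S(4r_j,\psi_j)$. Then $|\psi_j|\le1$ in $Q_4$ and $w_j\to0$ in $Q_2$. By \eqref{eq:thin} and interior estimates, the $\psi_j$ are equicontinuous on compact subsets of $(B_4\setminus V)\times(-16,0]$. The rescaled $Y_j$ tend to $0$, so the integral formula gives $\psi_j-w_j\to0$ pointwise in $Q_2\setminus(V\times\R)$. Thus $\psi_j\to0$ in $L^1(Q_2)$. Since $|\psi_j|$ is subcaloric, this contradicts $S(1,\psi_j)\ge\frac1{32}$.

\textbf{Step 2.} Let $m(r):=\sigma r^{2-\eps}+s^{1-\eps}r^{1+\eps}$. We have $m(4r)\le16m(r)$, and $S(2r,w)\le Cm(r)$ by Lemma \ref{lem:exit}(i). Also $S(r,\psi)\le C\sigma\le Cm(r)$ for $r\in[r_2,4r_2]$. Iterating \eqref{eq:psi} down to $r=C_1\sigma$ gives
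\begin{equation}\label{eq:psiup}
S(\sigma,\psi)\le C\big(\sigma^{3-\eps}+s^{1-\eps}\sigma^{1+\eps}\big).
\end{equation}

Now evaluate $\psi$ at $(\rho^2\xi,-\rho^4)$ with $\xi\in D_X$. At this point $|\nabla u_X|\le C\rho^2$, while $\de_tu_X\ge c\rho^{2\eps}$ by Lemma \ref{lem:temp}. Therefore
\[
S(\sigma,\psi)\ge c\rho^{2+2\eps}-C\sigma\rho^2\ge\tfrac c2\rho^{2+2\eps}.
\]
Since $(1-\gamma)(3-\eps)>2+2\eps$, the first term in \eqref{eq:psiup} is negligible. We obtain $s^{1-\eps}\ge c\rho^{1+\gamma+\eps+\gamma\eps}$. Hence $s\ge c\rho^{1+5\gamma/4}$, and \eqref{eq:slow} follows.
\end{proof}

\section{Smooth dependence on the singular point}\label{sec:smooth}

\subsection{Windows}
In this section points are written as $P=(x,-\rho^2)$ with $\rho>0$. Given an integer $N\ge2$, a radius $R$ and a centre $X_0\in K$, we set
\[
\eps:=\frac1{100N},\qquad L:=2\log_2\frac1R ,
\]
and we define
\begin{align*}
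\WW=\WW(X_0,R,N)&:=\{R^N\le\rho\le R^{0.01},\ |x|\le L\rho,\ u_{X_0}(P)\ge R^{1/2}\rho^2\},\\
\WW^+&:=\{(R/2)^N\le\rho\le R^{0.01},\ |x|\le(L+2)\rho,\ u_{X_0}(P)\ge R^{1/2}\rho^2\},\\
\TT&:=\{P\in\WW^+:|x|\le(L+1)\rho,\ u_{X_0}(P)=R^{1/2}\rho^2\}.
\end{align*}
Thus $\TT$ is the part of the boundary of the window that faces the ice. Note that halving $R$ replaces $L$ by $L+2$.

Let $R$ be small in terms of $N$, and let $P\in\WW^+$. Then
\begin{equation}\label{eq:sizes}
\rho\ge R^{2N},\qquad \rho^2\le\pn P^{2-\eps}\le R^{-0.02}\rho^2 .
\end{equation}
By Proposition \ref{prop:lip}, every $X\in K\cap\BB_R(X_0)$ satisfies
\begin{equation}\label{eq:close}
|u_X(P)-u_{X_0}(P)|\le R^{0.95}\pn P^{2-\eps}\le R^{0.93}\rho^2,\qquad\text{hence}\qquad u_X(P)\ge(R/2)^{1/2}\rho^2 .
\end{equation}

The following linear lemma is the source of the gain in our induction.

\begin{lemma}\label{lem:gain}
Given $\Lambda\ge1$, there is $N(n,\Lambda)$ such that the following holds for $N\ge N(n,\Lambda)$ and $R$ small in terms of $N,\Lambda$. Let $X_0\in K$, and let $W$ be caloric in a neighbourhood of $\WW^+$, with
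\[
|W|\le\Lambda\pn P^{2-\eps}\ \text{ on }\WW^+,\qquad |W|\le R^{0.1}\rho^2\ \text{ on }\TT .
\]
Then $|W(P)|\le\pn P^{2-\eps}$ for all $P\in\WW$ with $\rho\le R^{0.04}$.
\end{lemma}

\begin{proof}
Fix $N$ and suppose that the conclusion fails at points $P_i$, for radii $R_i\to0$ and corresponding centres and functions. Rescale parabolically by $\sigma_i:=\pn{P_i}$ and divide the functions by $\sigma_i^{2-\eps}$. We get functions $W_i$ and points $(x_i,t_i)$ with
\[
\pn{(x_i,t_i)}=1,\qquad |x_i|\le L_i|t_i|^{1/2},\qquad |W_i(x_i,t_i)|>1 .
\]
In particular $|t_i|\ge L_i^{-2}$.

We have $R_i^N\le\sigma_i\le L_iR_i^{0.04}$. By \eqref{eq:thin}, the rescaled sets $\WW^+$ eventually contain each compact subset of $(\R^n\setminus V)\times(-\infty,-4^{-N})$. On this set $W_i$ converges to a caloric function $W_\infty$ with $|W_\infty|\le\Lambda\pn P^{2-\eps}$. As before, $W_\infty$ is an affine function of $x$. Letting $t\uparrow-4^{-N}$, we find $|W_\infty|\le\Lambda2^{-N(2-\eps)}$ on $B_{2^{-N}}$. Therefore
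\begin{equation}\label{eq:affine}
|W_\infty(x)|\le\Lambda2^{-N/2}(1+|x|).
\end{equation}

It remains to carry this bound to $(x_i,t_i)$. Let $\mathcal D_i$ be the part of the rescaled $\WW^+$ where $-4\le t\le t_i$ and $|x|\le(L_i+1)|t|^{1/2}$. The function
\[
\Psi_i(x,t):=4\Lambda(L_i+1)^2\,e^{-(L_i+1)^2/4}\Big(\frac4{|t|}\Big)^{n/2}e^{|x|^2/(4|t|)}
\]
is caloric for $t<0$. It dominates $|W_i|$ at the points of $\mathcal D_i$ where $|x|=(L_i+1)|t|^{1/2}$. Moreover
\[
\Psi_i(x_i,t_i)\le4\Lambda(L_i+1)^2(2L_i)^ne^{-L_i/2}\to0 .
\]
At the points of $\mathcal D_i$ that come from $\TT$ we have $|W_i|\le4R_i^{0.1}$. Hence the function
\[
\big(|W_i|-4R_i^{0.1}-\Psi_i\big)_+\,\chi_{\mathcal D_i}
\]
is continuous, compactly supported and subcaloric in $\R^n\times[-4,t_i]$. With $\Gamma$ the heat kernel, it follows that
\[
|W_i(x_i,t_i)|\le o(1)+\int\Gamma(x_i-y,t_i+4)\,(|W_i|\chi_{\mathcal D_i})(y,-4)\,dy .
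\]
Dominated convergence and \eqref{eq:affine} give $1\le C(n)\Lambda2^{-N/2}$. This is false for $N\ge N(n,\Lambda)$.
\end{proof}

\subsection{Two explicit extensions}
Let $A=(A_j)_{j\ge0}$ be a sequence of numbers $A_j\ge1$. We say that $G\in C^\infty(\R^{n+1})$ is \emph{$(A,r)$-bounded} if
\[
|\de^\beta G|\le A_{|\beta|}\,r^{-|\beta|}\qquad\text{for all }\beta .
\]
For any set $F$ there is a cutoff that equals $1$ on $F$, is supported in the $r/2$-neighbourhood of $F$, and is $(A,r)$-bounded for a dimensional sequence $A$.

\begin{lemma}\label{lem:explicit}
Given integers $N,J\ge2$, there is a sequence $A$ such that the following holds for $R$ small in terms of $N,J$. Let $X_0\in F\subseteq K\cap\BB_R(X_0)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $P\in\WW^+$ and $\rho\ge R^{0.04}$, then the function $X\mapsto R^{-1}(u_X(P)-u_{X_0}(P))$ on $F$ has an $(A,R)$-bounded extension.
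\item Let $P\in\TT$ and $h:=R^{0.1}\rho$. There is a unit vector $e$ such that the points $P_j:=P+(jhe,0)$ satisfy
\[
P_j\in\WW^+,\qquad u_{X_0}(P_j)\ge h^2/4\qquad\text{for }1\le j\le J .
\]
Moreover, if we set
\[
\mathcal E(X):=\sum_{j=0}^J(-1)^j\binom Jj\sqrt{u_X(P_j)},
\]
then the function $\rho^{-1}R^{-0.09J}\mathcal E$ on $F$ has an $(A,R^{4N+1})$-bounded extension.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $u(X_0+P)\ge R^{0.58}$. By \eqref{eq:positive}, $u$ is positive in $X_0+P+\CC_d$ with $d=cR^{0.29}$. Its first derivatives are bounded and caloric in this cylinder, and $d^2\gg R$. Interior estimates give
\[
|\de^\beta u|\le C_\beta\, d^{-2(|\beta|-1)}\le C_\beta R^{1-|\beta|}\quad\text{in }\BB_{2R}(X_0+P),\quad|\beta|\ge1 .
\]
It suffices to multiply by a cutoff.

(ii) Let $\gamma:=1/(400N)$, so that $\rho^{2\gamma}\ge R^{0.01}$ by \eqref{eq:sizes}. For small $R$ and all $X\in F$, we have $|x|\le\rho^{1-\gamma}$ and, by \eqref{eq:close},
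\[
0<u_X(P)\le2R^{1/2}\rho^2\le\rho^{2+4\gamma}.
\]
By Proposition \ref{prop:window}, $u$ is flat at each $X+P$ at some scale at least $\ell:=R^{0.01}\rho$.

Let $e$ be the direction of flatness at $X_0+P$, and let $I$ be the segment from $P$ to $P_J$. Its length $Jh$ is at most $\ell/4$. By \eqref{eq:sqrt}, $\sqrt{u_{X_0}}$ increases along $I$ with slope at least $\frac12$. This proves the claims about $P_j$, and shows that $I\subset\WW^+$.

Let $r:=R^{4N+1}$. By \eqref{eq:sizes}, $r\ll R^{1/2}\rho^2\ll\ell^2$. Take $X_1\in F$ and any $X\in\BB_r(X_1)$. By \eqref{eq:close} and the Lipschitz continuity of $u$, the segment $X+I$ lies in $\{u>0\}\cap(X_1+P+\CC_{\ell/2})$. So the formula for $\mathcal E$ defines a smooth function on the $r$-neighbourhood of $F$. It is a finite difference of order $J$ along $X+I$, so \eqref{eq:sqrt} gives
\[
|\de^\beta\mathcal E|\le h^J\sup_{X+I}|\de_e^J\de^\beta\sqrt u|\le C_{\beta,J}\,h^J\ell^{1-J-2|\beta|}\le C_{\beta,J}\,\rho R^{0.09J}r^{-|\beta|}.
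\]
Again it suffices to multiply by a cutoff.
\end{proof}

\subsection{The trace algebras}
We first fix the parameters. There are a dimensional integer $n_\circ$ and a dimensional sequence $A^\circ$ with the following property. Each ball $\BB_R(X_0)$ admits $(A^\circ,R)$-bounded functions $\phi_1,\dots,\phi_{n_\circ}$, with supports of diameter less than $R/2$, whose sum is $1$ on the ball.

For every $k\ge2$ we define, in this order:
\begin{itemize}
\item $\Lambda_k:=2^{k+2}n_\circ e^{n+1}\max_{j\le k}A_j^\circ$;
\item an integer $N_k\ge\max\{2,N(n,\Lambda_k)\}$, nondecreasing in $k$, and $J_k:=50kN_k$;
\item the sequence $A^{(k)}$ given by Lemma \ref{lem:explicit} for $N_k$ and $J_k$;
\item a threshold $R_k\le\frac12$ such that, for $R\le R_k$, we may use \eqref{eq:sizes}, \eqref{eq:close}, Lemmas \ref{lem:gain} and \ref{lem:explicit} with these parameters, and the finitely many inequalities in the proof of Proposition \ref{prop:trace} that require $R$ to be small.
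\end{itemize}
These last inequalities involve only constants that have already been defined. Thus $R_k$ depends only on $u,K,k$.

Finally we set $\delta_0:=1$ and choose $\delta_1,\delta_2,\ldots>0$ recursively so that
\begin{equation}\label{eq:delta}
\delta_j\le\min\{R_{j+1},\delta_{j-1}/2\},\qquad \delta_j\max\{A_j^\circ,A_j^{(k)}\}\le\delta_k^{(4N_k+1)j}\quad\text{for }2\le k<j .
\end{equation}
A radius $R\le\delta_1$ has \emph{level} $k$ if $\delta_k<R\le\delta_{k-1}$. In that case $R\le R_k$, and $R/2$ has level $k$ or $k+1$.

For $G\in C^\infty(\R^{n+1})$ define
\[
\|G\|_R:=\sum_\beta\frac{\lambda_{|\beta|}(R)}{\beta!}\sup|\de^\beta G|,\qquad\text{where}\quad \lambda_j(R):=\prod_{i=1}^j\min\{R,\delta_i\},\quad\lambda_0:=1 .
\]

\begin{lemma}\label{lem:norm}
Let $R$ have level $k$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\|1\|_R=1$ and $\|GH\|_R\le\|G\|_R\|H\|_R$.
\item $\|G\|_R\le2^k\|G\|_{R/2}$.
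\item Let $A=A^\circ$ or $A=A^{(k)}$, and let $R^{4N_k+1}\le r\le R$. If $G$ is $(A,r)$-bounded, then
\[
\|G\|_R\le e^{n+1}(R/r)^k\max_{j\le k}A_j .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Leibniz rule, since $\lambda_{i+j}\le\lambda_i\lambda_j$.

For $i>k$ we have $\delta_i<R/2$. So only the first $k$ factors of $\lambda_j$ can change when $R$ is halved, which gives (ii).

For (iii), note that $\sum_{|\beta|=j}1/\beta!=(n+1)^j/j!$. If $j\le k$, then $\lambda_j(R)A_jr^{-j}\le(R/r)^kA_j$. If $j>k$, then \eqref{eq:delta} gives
\[
\lambda_j(R)A_jr^{-j}\le\delta_jA_j\delta_k^{-(4N_k+1)j}\le1 .\qedhere
\]
\end{proof}

For a finite set $F\subset\R^{n+1}$ and $g\colon F\to\R$, the \emph{trace norm} is
\[
\|g\|_{F,R}:=\inf\{\|G\|_R:G|_F=g\}.
\]
It is finite, as one sees by interpolating with trigonometric polynomials. It is submultiplicative and dominates $\max_F|g|$. In particular, the binomial series shows that for a constant $a>0$,
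\begin{equation}\label{eq:binomial}
\big\|\sqrt{a+g}-\sqrt a\,\big\|_{F,R}\le\frac{\|g\|_{F,R}}{\sqrt a}\qquad\text{if }\|g\|_{F,R}<a .
\end{equation}

\subsection{Induction on the radius}

\begin{proposition}\label{prop:trace}
Let $E\subseteq K$ be finite, let $R\le\delta_1$ have level $k$, and let $X_0\in E$. Set $F:=E\cap\BB_R(X_0)$ and $\eps:=1/(100N_k)$. For $P\in Q_{r_0}$ define the function
\[
w(P)\colon F\to\R,\qquad X\mapsto u_X(P)-u_{X_0}(P).
\]
Then
\begin{equation}\label{eq:claim}
\|w(P)\|_{F,R}\le R^{0.9}\pn P^{2-\eps}\qquad\text{for all }P\in\WW(X_0,R,N_k).
\end{equation}
\end{proposition}

\begin{proof}
Fix $E$. If $R$ is less than the smallest distance between points of $E$, then $F=\{X_0\}$ and $w=0$. It therefore suffices to prove the statement for $R$, assuming it for $R/2$ and all centres in $E$. We write $N=N_k$, $J=J_k$ and $\|\cdot\|=\|\cdot\|_{F,R}$.

\textbf{Step 1.} The bound \eqref{eq:claim} holds for $P\in\WW^+$ with $\rho\ge R^{0.04}$.

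Lemma \ref{lem:explicit}(i) and Lemma \ref{lem:norm}(iii) give $\|w(P)\|\le C_kR$. For small $R$ this is at most $R^{0.98}$, and $R^{0.98}\le R^{0.9}\rho^2$.

\textbf{Step 2.} For all $P\in\WW^+$,
\begin{equation}\label{eq:apriori}
\|w(P)\|\le\Lambda_kR^{0.9}\pn P^{2-\eps}\le\Lambda_kR^{0.88}\rho^2 .
\end{equation}

By Step 1 we may assume $\rho<R^{0.04}$, so that $\rho\le(R/2)^{0.01}$. For each $\phi_i$ whose support meets $F$, pick a point $X_i\in F$ in that support. The support is then contained in $\BB_{R/2}(X_i)$.

Let $k'\ge k$ be the level of $R/2$. Since $N_{k'}\ge N$, the definition of $\WW^+$ and \eqref{eq:close} show that $P\in\WW(X_i,R/2,N_{k'})$. By the inductive hypothesis, the function $X\mapsto u_X(P)-u_{X_i}(P)$ on $E\cap\BB_{R/2}(X_i)$ has an extension $G_i$ with
\[
\|G_i\|_{R/2}\le2R^{0.9}\pn P^{2-\eps}.
\]
The function
\[
G:=\sum_i\phi_i\,\big(G_i+u_{X_i}(P)-u_{X_0}(P)\big)
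\]
extends $w(P)$. By Lemma \ref{lem:norm} and \eqref{eq:close},
\[
\|G\|_R\le n_\circ\,e^{n+1}\max_{j\le k}A_j^\circ\,(2^{k+1}+1)\,R^{0.9}\pn P^{2-\eps}.
\]
This is the first inequality in \eqref{eq:apriori}. The second follows from \eqref{eq:sizes}.

\textbf{Step 3.} For $P\in\TT$ we have $\|w(P)\|\le R\rho^2$.

Take $h$, $P_j$ and $\mathcal E$ from Lemma \ref{lem:explicit}(ii). By Lemma \ref{lem:norm}(iii) and the choice $J=50kN$,
\[
\|\mathcal E\|\le C_k\,\rho R^{0.09J-4kN}\le C_kR\rho .
\]
Define functions on $F$ by
\[
v_j(X):=\sqrt{u_X(P_j)}-\sqrt{u_{X_0}(P_j)},\qquad 0\le j\le J .
\]
For $j\ge1$ we have $P_j\in\WW^+$ and $u_{X_0}(P_j)\ge R^{0.2}\rho^2/4$. So \eqref{eq:apriori} and \eqref{eq:binomial} give
\[
\|v_j\|\le2\Lambda_kR^{0.78}\rho .
\]
By the definition of $\mathcal E$,
\[
v_0=\mathcal E-\mathcal E(X_0)-\sum_{j=1}^J(-1)^j\binom Jjv_j .
\]
Hence $\|v_0\|\le R^{0.77}\rho$ for small $R$. Since $u_{X_0}(P)=R^{1/2}\rho^2$, we have $w(P)=v_0\,(2R^{1/4}\rho+v_0)$. Therefore $\|w(P)\|\le3R^{1.02}\rho^2\le R\rho^2$.

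\textbf{Step 4.} Let $\mu$ be a linear functional of norm one on $(\R^F,\|\cdot\|)$, and set
\[
W(P):=R^{-0.9}\mu(w(P)).
\]
This is a linear combination of the functions $u_X-u_{X_0}$ with $X\in F$. By \eqref{eq:close} all the $u_X$ are positive on $\WW^+$, so $W$ is caloric in a neighbourhood of $\WW^+$. By Steps 2 and 3, Lemma \ref{lem:gain} applies with $\Lambda=\Lambda_k$. It gives $|W(P)|\le\pn P^{2-\eps}$ for $P\in\WW$ with $\rho\le R^{0.04}$.

Taking the supremum over $\mu$ proves \eqref{eq:claim} for these points. Step 1 covers the others.
\end{proof}

The bound does not depend on $E$, so we can pass from finite sets to $K$.

\begin{corollary}\label{cor:extension}
Let $\xi\in D_{X_\circ}$, let $\rho$ be small, and set $P:=(\rho\xi,-\rho^2)$. Then there is $G\in C^\infty(\R^{n+1})$ such that
\[
G(X)=u(X+P)-u(X_\circ+P)\quad\text{for }X\in K\cap\BB_\rho(X_\circ),
\]
and $|\de^\beta G|\le2\rho^{9/5}$ for $|\beta|=1$.
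\end{corollary}

\begin{proof}
Take $R=\rho$ and let $k$ be its level. By \eqref{eq:thin}, $P\in\WW(X_\circ,R,N_k)$. Let $E_i\ni X_\circ$ be an increasing sequence of finite sets whose union is dense in $K$. Proposition \ref{prop:trace} gives functions $G_i$ that take the required values on $E_i\cap\BB_\rho(X_\circ)$ and satisfy
\[
\|G_i\|_\rho\le2\rho^{2.9-\eps}\le2\rho^{2.8}.
\]
Every weight $\lambda_j(\rho)$ is positive, so the $G_i$ are bounded in every $C^j(\R^{n+1})$. A subsequence converges in $C^\infty_{\rm loc}$ to some $G$. By continuity $G$ takes the required values on $K\cap\BB_\rho(X_\circ)$. The bound on first derivatives follows from $\lambda_1(\rho)=\rho$.
\end{proof}

\section{The geometry of the singular set}\label{sec:geometry}
For $X\in\Sigma$, let $\mathcal I_X$ be the set of differentials $d\Phi(X)$, where $\Phi$ is $C^\infty$ near $X$ and vanishes on $\Sigma$ near $X$. It is a linear subspace of $(\R^{n+1})^*$, and in particular it is closed.

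\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\xi\in D_{X_\circ}$. For small $\rho$, take $P$ and $G$ from Corollary \ref{cor:extension} and set
\[
\Phi_\rho(X):=u(X+P)-u(X_\circ+P)-G(X).
\]
Since $u(X_\circ+P)>0$, the function $\Phi_\rho$ is smooth near $X_\circ$. It vanishes on $\Sigma$ near $X_\circ$. Hence $d\Phi_\rho(X_\circ)\in\mathcal I_{X_\circ}$.

By \ref{K1}, \ref{K2} and interpolation, $\nabla u(X_\circ+P)=\rho\nabla p_{X_\circ}(\xi)+o(\rho)$. By Lemma \ref{lem:temp}, $\de_tu(X_\circ+P)\ge c\rho^{1/2}$. The first derivatives of $G$ are $O(\rho^{9/5})$. Therefore
\[
d\Phi_\rho(X_\circ)=\big(\rho\nabla p_{X_\circ}(\xi)+o(\rho)\big)\cdot dx+\theta_\rho\,dt,\qquad\theta_\rho\ge\tfrac c2\rho^{1/2}.
\]
Dividing by $\theta_\rho$ and letting $\rho\downarrow0$, we find $dt\in\mathcal I_{X_\circ}$. Subtracting $\theta_\rho\,dt$, dividing by $\rho$ and letting $\rho\downarrow0$, we find $\nabla p_{X_\circ}(\xi)\cdot dx\in\mathcal I_{X_\circ}$.

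The set $D_{X_\circ}$ has nonempty interior, so the vectors $\nabla p_{X_\circ}(\xi)$ span $\{p_{X_\circ}=0\}^\perp$. Thus $\mathcal I_{X_\circ}$ contains the annihilator of $\{p_{X_\circ}=0\}\times\{0\}$, which has dimension $n+1-m$. Choose $n+1-m$ smooth functions that vanish on $\Sigma$ near $X_\circ$ and whose differentials form a basis of this annihilator. By the implicit function theorem, their common zero set is the required manifold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $X\in\Sigma_m$, let $T_X\subseteq\R^{n+1}$ be the common kernel of the elements of $\mathcal I_X$, and let $d(X):=\dim T_X$. By Theorem \ref{thm:main}, $d(X)\le m$ and $dt$ vanishes on $T_X$.

Choose functions that realize a basis of $\mathcal I_X$. They define a smooth manifold $\MM_X$ of dimension $d(X)$ that contains $\Sigma\cap U_X$, for some open neighbourhood $U_X$ of $X$. If $X'\in\Sigma_m\cap U_X$, then $T_{X'}\subseteq T_{X'}\MM_X$. When $d(X')=d(X)$ the two spaces coincide, so $X'$ is a critical point of $t|_{\MM_X}$. For each $d$, cover the set $\{X\in\Sigma_m:d(X)=d\}$ by countably many of its neighbourhoods $U_X$. This proves (i).

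For (ii) we may discard the manifolds of dimension less than $m$. Let $X$ be a critical point of $\tau:=t|_{\MM_i}$, where $\MM_i$ has dimension $m$ and contains $\Sigma$ near $X$. We work in a countable atlas of $\MM_i$. If all derivatives of $\tau$ vanish at $X$, then $X$ has the stated property. Otherwise let $j\ge2$ be the least order of a nonvanishing derivative. Then $X$ is a regular point of the zero set of some derivative of $\tau$ of order $j-1$. Such points lie on countably many smooth hypersurfaces of $\MM_i$.

Finally, the critical values of a $C^k$ function of $d\ge1$ variables form an $\mathcal H^{d/k}$-null set \cite[Theorem 3.4.3]{F69}. Letting $k\to\infty$, (iii) follows from (i).
\end{proof}

\begin{thebibliography}{CCT26}
\bibitem[BL25]{BL25} R.~Bamler, Y.~Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, preprint (2025).
\bibitem[B06]{B06} A.~Blanchet, \emph{On the singular set of the parabolic obstacle problem}, J. Differential Equations 231 (2006), 656--672.
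\bibitem[C77]{C77} L.~Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977), 155--184.
\bibitem[C98]{C98} L.~Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.
\bibitem[CF79]{CF79} L.~Caffarelli, A.~Friedman, \emph{Continuity of the temperature in the Stefan problem}, Indiana Univ. Math. J. 28 (1979), 53--70.
\bibitem[CPS04]{CPS04} L.~Caffarelli, A.~Petrosyan, H.~Shahgholian, \emph{Regularity of a free boundary in parabolic potential theory}, J. Amer. Math. Soc. 17 (2004), 827--869.
\bibitem[CCT26]{CCT26} M.~Carducci, R.~Colombo,C.~Torres-Latorre, \emph{The singular set in the thin Stefan problem}, arXiv:2610.10751.
\bibitem[Col25]{Col25} G.~Colombo, \emph{Generic regularity in time for solutions of the Stefan problem in $4+1$ dimensions}, arXiv:2504.11876.
\bibitem[F69]{F69} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.
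\bibitem[F06]{F06} C.~Fefferman, \emph{Whitney's extension problem for $C^m$}, Ann.\ of Math. 164 (2006), 313--359.
\bibitem[FRS20]{FRS20} A.~Figalli, X.~Ros-Oton, J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.
\bibitem[FRS24]{FRS24} A.~Figalli, X.~Ros-Oton, J.~Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. 37 (2024), 305--389.
\bibitem[FS19]{FS19} A.~Figalli, J.~Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019), 311--366.
\bibitem[FZ25]{FZ25} F.~Franceschini, W.~Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, Anal. PDE 18 (2025), 199--264.
\bibitem[KN77]{KN77} D.~Kinderlehrer, L.~Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977), 373--391.
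\bibitem[LM15]{LM15} E.~Lindgren, R.~Monneau, \emph{Pointwise regularity of the free boundary for the parabolic obstacle problem}, Calc. Var. Partial Differential Equations 54 (2015), 299--347.
\bibitem[MR26]{MR26} A.~Mart\'inez, X.~Ros-Oton, \emph{Dimension of the singular set in the parabolic obstacle problem}, arXiv:2603.06352.
\bibitem[P98]{P98} W.~Paw\l ucki, \emph{Examples of functions $C^k$-extendable for each $k$ finite, but not $C^\infty$-extendable}, Banach Center Publ. 44 (1998), 183--187.
\bibitem[S97]{S97} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.
\bibitem[SWX25]{SWX25} A.~Sun, Z.~Wang, J.~Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, preprint (2025).
\bibitem[W34]{W34} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.
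\end{thebibliography}

\end{document}
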